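\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[lmargin=1.05in,rmargin=1.05in,tmargin=1in,bmargin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{rmk}{Remark}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\numberwithin{equation}{section}
\newtheorem{ourtheorem}{Theorem}
\newtheorem{ourcorollary}[ourtheorem]{Corollary}
\newtheorem{ourconjecture}[ourtheorem]{Conjecture}

\newcommand{\bdy}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ex}{\mathbb E}
\newcommand{\HD}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
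\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\s}{\mathfrak s}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\newcommand{\gammas}{\boldsymbol\gamma}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}
\newcommand{\cfhat}{\widehat{\mathit{CF}}}
\newcommand{\hfkhat}{\widehat{\mathit{HFK}}}
\newcommand{\cfk}{\mathit{CFK}}
\newcommand{\sfh}{\mathit{SFH}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\spinc}{\mathrm{spin}^c}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Torsion dominates the Heegaard Floer homology of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost all of the integral Heegaard Floer homology of a random 3-manifold is torsion. For random Heegaard splittings of any genus at least three, and for every prime $p$, the dimension of $\hfhat$ over $\F_p$ exceeds its dimension over $\Q$ by an exponential factor.
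\end{abstract}

\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o defined the Heegaard Floer homology $\hfhat(Y)$ of a closed, oriented 3-manifold as an abelian group \cite{OS04a, OS04b}. Most later work has used coefficients in $\F_2$, so that no moduli space has to be oriented, and restoring the signs has been a long project. Ozsv\'ath, Stipsicz, and Szab\'o found combinatorial signs for nice diagrams \cite{OSS14}, Knowles and Petkova carried these over to bordered diagrams with torus boundary \cite{KP21}, and Abouzaid and Manolescu equipped the analytic theory with canonical orientations \cite{AM25}. Behind this work lies a basic question: how far is the theory over $\Z$ from the theory over $\F_2$?

For over twenty years, every group $\hfhat(Y;\Z)$ that was computed turned out to be free. Jabuka and Mark found torsion in the other versions of the theory for the product of a surface and a circle, but not in the hat version \cite{JM08}. The first examples with torsion in $\hfhat$ were given very recently by Cheng, Li, and Wang \cite{CLW26}, who realized every finite cyclic group as a summand and so answered Problem~3.54 of the K3 list. Their manifolds are surgeries on knots designed for the purpose, and their example with $2$-torsion comes from a $38\times 38$ grid diagram. One might conclude that torsion is a rare and small correction to the rational theory.

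In this paper we prove the opposite. We use the model of random 3-manifolds introduced by Dunfield and Thurston \cite{DT06}. Let $\Mod$ be the mapping class group of a closed surface of genus $g$, and for $\phi\in\Mod$ let $Y_\phi$ be the result of gluing two handlebodies by $\phi$. Let $\nu$ be a finitely supported probability measure on $\Mod$ whose support generates a finite index subgroup as a semigroup. Let $w_n$ be the product of $n$ independent $\nu$-random elements, and write $Y_n=Y_{w_n}$. With probability tending to one, $Y_n$ is a rational homology sphere \cite{DT06} and, if $g\geq 2$, is hyperbolic \cite{Mah10}.

\begin{ourtheorem}\label{thm:main}
Suppose $g\geq 3$. There are constants $\Lambda_0>0$ and $\Lambda_2,\Lambda_3,\Lambda_5,\dots$, depending on $\nu$, such that
\[\frac1n\log\dim\hfhat(Y_n;\Q)\to\Lambda_0\qquad\text{and}\qquad \frac1n\log\dim\hfhat(Y_n;\F_p)\to\Lambda_p\]
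in probability, and
\[\Lambda_p>\Lambda_0\quad\text{for every prime }p.\]
Moreover, $\Lambda_p\to\Lambda_0$ as $p\to\infty$, so the growth rate takes infinitely many values as the characteristic varies.
\end{ourtheorem}

The universal coefficient theorem turns this into a statement about the integral groups.

\begin{ourcorollary}\label{cor:main}
Suppose $g\geq 3$, and fix a prime $p$. There is $c>0$ such that, with probability tending to one, the number of cyclic summands of the $p$-primary torsion of $\hfhat(Y_n;\Z)$ is at least $e^{cn}$ times the rank of $\hfhat(Y_n;\Z)$. In particular, the order of the torsion subgroup is at least doubly exponential in $n$.
\end{ourcorollary}

Thus, for a typical 3-manifold, all but an exponentially small fraction of the group $\hfhat(Y;\F_2)$ comes from $2$-torsion. By comparison, the order of $H_1(Y_n;\Z)$ grows only exponentially \cite{BBG18}, and this group has at most $g$ cyclic summands.

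The proof needs a supply of torsion in a fixed Heegaard genus. We give a construction, independent of \cite{CLW26}, which produces every prime already in genus three.

\begin{ourtheorem}\label{thm:three}
For every prime $p$ and every $M>0$, there is a rational homology sphere $Y$ with a Heegaard splitting of genus three such that
\[\dim\hfhat(Y;\F_p)>M\cdot\dim\hfhat(Y;\Q).\]
\end{ourtheorem}

The other ingredient is a pairing inequality, which holds over every field and stands in for an integral bordered theory in higher genus. It says that the dimension of $\hfhat(Y_\phi)$ behaves like a matrix coefficient of a representation of $\Mod$: after taking a maximum over finitely many closures it is submultiplicative, and at a random place in a word it is also supermultiplicative, up to a constant. A long random word contains a gluing map from Theorem~\ref{thm:three} a linear number of times, and we show that a definite proportion of these occurrences multiply the ratio of the two dimensions by a fixed factor.

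We do not treat genus two. We expect that the same phenomenon occurs for integer homology spheres and for knots.

\begin{ourconjecture}\label{conj}
The inequality $\Lambda_p>\Lambda_0$ also holds for random walks on the Torelli group in genus at least three, and for the knot Floer homology of random plats with sufficiently many bridges.
\end{ourconjecture}

\subsection*{Organization} Section~\ref{sec:background} collects the facts about Floer homology that we use, and sets up notation for Heegaard splittings. In Section~\ref{sec:torsion} we construct torsion and prove Theorem~\ref{thm:three}. In Section~\ref{sec:twists} we show that generic Dehn twists cannot make Floer homology much smaller. The pairing inequality is proved in Section~\ref{sec:pairing}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:random}. Section~\ref{sec:discussion} explains what is missing for Conjecture~\ref{conj}.

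\section{Background}\label{sec:background}

\subsection{Heegaard Floer homology over $\Z$}

All 3-manifolds are compact and oriented, and are connected unless we say otherwise. For closed $Y$, we let $\cfhat(Y)$ be the Floer complex over $\Z$ with the canonical orientations of \cite{AM25}, summed over all $\spinc$ structures. For a rational homology sphere all coherent orientation systems are equivalent, so this is the complex of \cite{OS04a}. Given a field $\F$, write
\[r(Y)=\dim_\F\hfhat(Y;\F).\]
When the field matters, we write $r_0$ for $\F=\Q$ and $r_p$ for $\F=\F_p$. If the $p$-primary torsion of $\hfhat(Y;\Z)$ is a sum of $t_p$ cyclic groups, then
\begin{equation}\label{eqn:uct}
r_p(Y)=r_0(Y)+2t_p.
\end{equation}

Three manifolds form a \emph{triad} if they are obtained by filling a torus boundary component of one manifold along three slopes which pairwise intersect once.

\begin{prop}\label{prop:basic}
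Over any field, the following hold.
\begin{enumerate}
\item If the closed manifolds $Y,Y',Y''$ form a triad, then $r(Y)\leq r(Y')+r(Y'')$.
\item We have $r(Y\#Y')=r(Y)\,r(Y')$, and $r(L)=|H_1(L)|$ for a lens space $L$.
\end{enumerate}
\end{prop}

The first part is the surgery exact triangle \cite[Section 9]{OS04b}, proved for canonical orientations in \cite[Section 6]{AM25}. The connected sum formula is \cite[Proposition 6.1]{OS04b}. It applies to canonical orientations because these are induced by the Lie group Pin structures on the Heegaard tori, and the tori for a connected sum are products.

\subsection{Knot Floer complexes}

Let $K$ be an oriented knot in a rational homology sphere $Y$, with a doubly pointed diagram $(S,\alphas,\betas,w,z)$, and let $\s$ be a $\spinc$ structure on $Y$. The complex $\cfk(Y,K,\s)$ is the free $\Z[U,V]$-module on the generators in the class $\s$, and its differential counts a disk $\phi$ with weight $U^{n_w(\phi)}V^{n_z(\phi)}$. The Alexander grading is defined up to a shift by
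\[A(\x)-A(\y)=n_z(\phi)-n_w(\phi),\qquad \phi\in\pi_2(\x,\y).\]
The graded homotopy type of this complex is an invariant, and the complex of a connected sum is the tensor product of the complexes of the summands \cite{OS04c}, \cite[Sections 3 and 5]{OS11}. Setting $U=0$ and $V=1$ gives $\cfhat(Y,\s)$.

We say that $C'$ is a \emph{retract} of $C$ if there are homogeneous chain maps $C'\to C\to C'$ whose composition is homotopic to the identity.

\subsection{Sutured Floer homology}

We use sutured Floer homology \cite{Juh06} only for disjoint unions of handlebodies. These have $H_2=0$, so there is again a single class of orientation systems. The dimension of $\sfh$ over $\F$ is multiplicative under disjoint union, and does not change when a product $1$-handle is attached along the sutures \cite[Section 9]{Juh06}. If a knot $K\subset Y$ has a Seifert surface $R$ of genus $h$, and $Y(R)$ is the complementary sutured manifold, then $\sfh(Y(R))\cong\hfkhat(Y,K,h)$ by \cite[Theorem 1.5]{Juh08}. We need the following consequence.

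\begin{lem}\label{lem:top}
Suppose $Y$ is a rational homology sphere and $h\geq 1$. Let $Y'$ be obtained by $2h$-surgery on $K$. Then $\dim\sfh(Y(R);\F)\leq r(Y)+r(Y')$.
\end{lem}

\begin{proof}
Let $C$ be the reduced model of $\cfk^\infty(Y,K)$ over $\F$, summed over $\spinc$ structures. It is supported in $|j-i|\leq h$. By the large surgery formula \cite[Theorem 4.4 and Remark 4.3]{OS04c} (see also \cite[Theorem 6.1]{OS11}), the complex $C\{\max(i,j-h+1)\geq 0\}$ computes a summand of $\mathit{HF}^+(Y')$. It surjects onto $C\{i\geq 0\}$, which computes $\mathit{HF}^+(Y)$. The kernel is $C\{i=-1,\,j=h-1\}\cong\hfkhat(Y,K,h)$, on which both $U$ and the differential vanish. Taking mapping cones of $U$ on the three complexes gives $2\dim\hfkhat(Y,K,h)\leq r(Y)+r(Y')$.
\end{proof}

\subsection{Heegaard splittings and Dehn twists}\label{ssec:splittings}

Fix a closed oriented surface $\Sigma$ of genus $g$. A \emph{left cap} is a 3-manifold whose boundary is identified with $\Sigma$, and a \emph{right cap} is one whose boundary is identified with $-\Sigma$. We regard a mapping class as its mapping cylinder, and denote gluing by juxtaposition. Fix a handlebody $H$ as a left cap, and let $H'$ be its mirror image. Then $Y_\phi=H\phi H'$, and we abbreviate $r(Y_\phi)$ to $r(\phi)$. The left caps which are handlebodies are the caps $Hu$ with $u\in \Mod$, and the right ones are the caps $vH'$. Fix $s_0\in\Mod$ with $Y_{s_0}=S^3$.

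Let $c$ be a simple closed curve on a closed surface $F$ in a 3-manifold. The exterior of $c$ has a meridian $\mu$ and a longitude $\lambda$ determined by $F$. With suitable orientations, filling along $\mu+n\lambda$ amounts to cutting along $F$ and regluing by the power $\tau_c^n$ of the Dehn twist. Filling along $\lambda$, which we call \emph{level surgery}, inserts along $F$ the cobordism made of a $2$-handle attached along $c$ followed by the dual $1$-handle. The slopes $\mu+n\lambda$, $\mu+(n+1)\lambda$, and $\lambda$ give a triad.

A cap determines the Lagrangian subspace of $H_1(\Sigma;\Q)$ consisting of the classes which vanish in it. The union of two handlebodies is a rational homology sphere exactly when their Lagrangians are transverse. We will use twice that the rational points of a variety are quasi-compact in the Zariski topology.

\section{Torsion in genus three}\label{sec:torsion}

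\subsection{Truncating a knot complex}

Consider free $\Z[U,V]$-modules with bases that are homogeneous for the Alexander grading, and maps that preserve this grading. The matrix entry of such a map from $\x$ to $\y$ is a combination of monomials $U^aV^b$ with $b-a=A(\x)-A(\y)$.

\begin{defn}
Let $m\in\Z$, and set $A'(\x)=\min(A(\x),m)$. The \emph{truncations} $\tr^U_m$ and $\tr^V_m$ keep the basis and replace $A$ by $A'$. They replace a monomial $U^aV^b$ in the entry from $\x$ to $\y$ by
\[U^aV^{\,a+A'(\x)-A'(\y)}\qquad\text{and}\qquad U^{\,b-A'(\x)+A'(\y)}V^b,\]
respectively.
\end{defn}

The new exponent lies between $a$ and $b$, so it is non-negative, and the rule is compatible with composition. Thus truncations are additive functors, and preserve homotopy equivalences and retracts.

Truncations are realized by knots in large surgeries. Over $\F_2$, this is essentially the formula of Truong for cables of a meridian \cite{Tru21}, which extends \cite{HKMP19} and was generalized by Zhou \cite{Zho22}. We need it over $\Z$, and so we include a proof. It follows the proof of the large surgery formula \cite[Theorem 4.1]{OS04c}, \cite[Theorem 4.1]{OS11}.

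\begin{lem}\label{lem:wind}
Let $K$ be a knot in a rational homology sphere $Y$, with exterior $E$, meridian $\mu$, and a longitude $\lambda$.
\begin{enumerate}
\item Over any field, $r(E(\lambda+N\mu))\geq N\,r(Y)-O(1)$ as $N\to\infty$.
\item Let $C=\cfk(Y,K,\s)$, and let $C'$ be $\tr^U_mC$ or $\tr_m^VC$. Then $C'\simeq\cfk(Y',K',\s')$ for a knot $K'$ in a rational homology sphere $Y'$. Moreover, $Y'$ is a Dehn filling of $E$, and the exterior of $K'$ is obtained from $E$ by attaching a $1$-handle and then a $2$-handle.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a diagram $(S,\alphas,\betas,w,z)$ for $K$ in which the last curve $\beta_h$ is the meridian $\mu$ and meets $\alphas$ in a single point, on $\alpha_h$. Let $\cA$ be an annular neighborhood of $\mu$ which misses the other $\beta$-curves and meets $\alphas$ in one arc, with $w$ near its bottom and $z$ near its top. Form $\gammas$ from $\betas$ by replacing $\mu$ with a longitude $\gamma_h$ which spirals through $\cA$ and is independent of $N$ outside $\cA$. In $\cA$, it meets $\mu$ once and meets $\alpha_h$ in points $p_1,\dots,p_N$, from bottom to top. Up to a bounded shift of $N$, the diagram $(S,\alphas,\gammas)$ represents $Y'=E(\lambda\pm N\mu)$, where the sign is the direction of the spiral. This is a rational homology sphere for large $N$.

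The curves $\alpha_h$ and $\gamma_h$ cut $\cA$ into regions $D_0,\dots,D_{N+1}$, where the four quadrants at $p_j$ are $D_{j-1},D_j,D_{j+1},D_j$ in cyclic order. We place $w$ in $D_0$ and $z$ in $D_{N+1}$. For a generator $\x$ of $(S,\alphas,\betas)$, let $\x_k$ be obtained by replacing $\alpha_h\cap\mu$ with $p_k$. The remaining generators of $(S,\alphas,\gammas)$ are called exterior, and their number is independent of $N$.

\emph{Domains.} At $p_j$, the corner condition for a domain prescribes the second difference of its multiplicities in $D_{j-1},D_j,D_{j+1}$. This gives a sign $\e$, which changes with the direction of the spiral, with the following property. If $\phi\in\pi_2(\x,\y)$ and $\e(k-l)=A(\x)-A(\y)$, then there is a domain $\phi'\in\pi_2(\x_k,\y_l)$ which agrees with $\phi$ outside $\cA$ and has multiplicity
\begin{equation}\label{eqn:mult}
n_w(\phi)+\e\big(\min(k,j)-\min(l,j)\big)
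\end{equation}
in $D_j$. Indeed, \eqref{eqn:mult} equals $n_w(\phi)$ for $j\leq 1$, equals $n_z(\phi)$ for $j\geq N$, and has second difference $-\e$ at $k$ and $\e$ at $l$. As $Y'$ is a rational homology sphere, all domains from $\x_k$ to $\y_l$ arise in this way.

\emph{$\mathit{Spin}^c$ classes.} The difference class of any two generators $\x_k,\y_l$ is the image in $H_1(E)/\langle\lambda\pm N\mu\rangle$ of $e(\x,\y)\pm(k-l)\mu$, where $e(\x,\y)\in H_1(E)$ is independent of $N$. Now $H_1(E;\Q)=\Q\mu$. Hence there is a constant $c$ such that, for $c\leq k\leq N-c$, the difference class vanishes only if $e(\x,\y)\pm(k-l)\mu=0$. In that case $\y$ is in the same class $\s$ as $\x$, and $l$ is determined by $\y$. Enlarging $c$, we can assume that for every $\y$ in $\s$ the index $l=k-\e(A(\x)-A(\y))$ lies in $[1,N]$. Fix $\x$ in $\s$. We conclude that for all but boundedly many $k$, the class $\mathfrak t$ of $\x_k$ contains no exterior generator, and consists of exactly one generator $\y_l$ for each $\y$ in $\s$. Different choices of $\s$ and $k$ give different classes $\mathfrak t$.

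\emph{Differentials.} For such a class, the complex $\cfk(S,\alphas,\gammas,w,z;\mathfrak t)$ is isomorphic to $C$. To see this, note that $p_l$, $\alpha_h\cap\mu$, and $\gamma_h\cap\mu$ are the vertices of an immersed triangle in $\cA$ which misses $w$ and $z$. Together with small triangles along the other curves, it gives a class $\psi_\y$ joining $\y_l$ and $\y$, which has a unique holomorphic representative. By the construction of $\phi'$, all the classes $\psi_\y$ lie in one $\spinc$ structure on the surgery cobordism. Counting holomorphic triangles in this $\spinc$ structure with weights $U^{n_w}V^{n_z}$ gives a chain map between the two complexes, in one direction or the other according to $\e$. Every other non-negative triangle class differs from some $\psi_\y$ by thin periodic domains and a non-zero, non-negative domain of $(S,\alphas,\betas)$. Such domains define a strict partial order on the finitely many monomials $U^aV^b\y$ of each bigrading. The chain map is triangular for this order, with $\pm1$ on the diagonal, so it is an isomorphism.

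Setting $U=0$, $V=1$ and summing over $\s$ and $k$ proves (1).

For (2), note that $A(\y_l)=\e l$ up to a shift. If $\e=1$, move the basepoint $z$ to $D_j$. By \eqref{eqn:mult}, this keeps the powers of $U$ and replaces the Alexander grading $l$ by $\min(l,j)$. If $\e=-1$, move $w$ to $D_j$ instead. This keeps the powers of $V$ and replaces $-l$ by $\min(-l,-j)$. For suitable $j$ we obtain $\tr^U_m C$ and $\tr^V_mC$, respectively. Let $K'$ be the knot given by the new basepoints. They are joined by an arc in $\cA\setminus\alphas$, which lies in $\bdy E$. So $K'$ is the union of a boundary-parallel arc in $E$ and a trivial arc in the $3$-ball that remains after attaching a $2$-handle to $E$ along $\gamma_h$. Removing a boundary-parallel arc has the same effect as attaching a $1$-handle, and the last claim follows.
\end{proof}

\subsection{A manifold with $p$-torsion}

\begin{defn}
A 3-manifold has \emph{width at most $k$} if it is built from a ball by attaching $1$- and $2$-handles in any order, and a final $3$-handle if it is closed, so that every intermediate boundary is connected and of genus at most $k$. For a cobordism between connected surfaces we make the same definition, starting from a collar of the incoming boundary.
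\end{defn}

\begin{lem}\label{lem:knot}
There is a knot $K$ in a rational homology sphere, with exterior of width at most two, whose complex in some $\spinc$ structure has a retract $\mathcal K$ with basis $P,Q,R,T$ and differential
\[\bdy P=V^2Q+UV R,\qquad \bdy Q=-U^2T,\qquad \bdy R=UV\,T.\]
Here $A(Q)=-2$ and $A(P)=A(R)=A(T)=0$.
\end{lem}

\begin{proof}
The complex $C$ of the torus knot $T_{4,5}$ is a staircase \cite{OS05}. Indexing generators by their Alexander gradings, its differential is
\[\bdy b_5=Ua_6+V^3a_2,\qquad \bdy b_0=U^2a_2+V^2a_{-2},\qquad \bdy b_{-5}=U^3a_{-2}+Va_{-6}.\]
In $C\otimes C$, let
\begin{align*}
P&=b_0\otimes b_0, & Q&=a_{-2}\otimes b_0-b_0\otimes a_{-2},\\
R&=a_2\otimes b_0-b_0\otimes a_2, & T&=a_2\otimes a_{-2}-a_{-2}\otimes a_2.
\end{align*}
Then $\bdy P=V^2Q+U^2R$, $\bdy Q=-U^2T$, and $\bdy R=V^2T$. So these elements span a subcomplex $\mathcal K_0$ which is the Koszul resolution of $\Z[U,V]/(U^2,V^2)$. The coefficient of $a_2\otimes a_{-2}$ in any boundary lies in the ideal $(U^2,V^2)$, and its coefficient in $T$ is $1$. Taking this coefficient therefore lifts to a chain map $C\otimes C\to\mathcal K_0$ whose restriction to $\mathcal K_0$ is homotopic to the identity. Thus $\mathcal K_0$ is a retract of the complex of $T_{4,5}\#T_{4,5}$.

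In $\mathcal K_0$ we have $A(R)=2$, and the other three gradings are as in the statement. Applying $\tr_1^U$ gives $A(R)=1$, and changes the arrows into and out of $R$ to $U^2V$ and $V$. Applying $\tr_0^V$ next gives $A(R)=0$, and changes both of them to $UV$. The arrows at $Q$ are unaffected. Hence $\mathcal K=\tr^V_0\tr^U_1\mathcal K_0$, and we obtain $K$ by using Lemma~\ref{lem:wind}(2) twice.

Since $T_{4,5}$ has a doubly pointed diagram of genus one, its exterior is built from a collar of a meridional annulus by attaching one $1$-handle and one $2$-handle. So taking the connected sum with $T_{4,5}$ changes a knot exterior by a $1$-handle followed by a $2$-handle. The same is true of the two truncations. Starting from the exterior of the unknot, the boundary alternates between genus one and genus two.
\end{proof}

Modulo $UV$, the complex $\mathcal K$ contains the chain $P\to Q\to T$. We now show that in a tensor power, the composition of these two arrows becomes a Lefschetz operator. The failure of the hard Lefschetz property over $\Z$ is also the source of the torsion in \cite{JM08}.

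\begin{prop}\label{prop:torsion}
For every prime $p$ there is a rational homology sphere $X_p$ of width at most three such that $\hfhat(X_p;\Z)$ has $p$-torsion.
\end{prop}

\begin{proof}
Let $n=2p-1$, and let $K_n$ be the connected sum of $n$ copies of the knot $K$ from Lemma~\ref{lem:knot}. The exterior of $K_{i+1}$ is obtained from the boundary connected sum of the exteriors of $K_i$ and $K$ by attaching a $2$-handle. We can build the exterior of $K$ on a disk in the boundary torus of the exterior of $K_i$, passing only through surfaces of genus at most $1+2$. So the exterior of $K_n$, and each of its fillings, has width at most three.

Apply Lemma~\ref{lem:wind}(2) to $K_n$ and $\tr^V_{-2}$, and let $X_p$ be the resulting filling. Let $G$ be the complex obtained from $\tr^V_{-2}(\mathcal K^{\otimes n})$ by setting $U=0$ and $V=1$. Then $H_*(G)$ is a summand of $\hfhat(X_p;\Z)$.

A basis of $G$ consists of the words of length $n$ in $P,Q,R,T$. A word with $q$ letters $Q$ has truncated grading $-2\max(q,1)$. From the definition of $\tr^V_{-2}$, an arrow $P\to Q$ out of this word survives in $G$ exactly when $q\geq 1$, an arrow $Q\to T$ survives exactly when $q=1$, and no arrow involving $R$ survives. Let $G_q$ be the span of the words with $q$ letters $Q$ and no letter $R$. Let $d_V$ and $d_U$ be the derivations with $d_VP=Q$ and $d_UQ=-T$ which vanish on the other letters. Then $G$ has the summand
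\[G_0\xleftarrow{\ d_U\ }G_1\xrightarrow{\ d_V\ }G_2\xrightarrow{\ d_V\ }G_3\xrightarrow{\ d_V\ }\cdots,\]
and so $H_*(G)$ contains $G_0/d_U(G_1\cap\ker d_V)$ as a subgroup. The complex $(\bigoplus_{q\geq0} G_q,d_V)$ is the $n$th tensor power of $(P\to Q)\oplus T$, so its homology is generated by $T^{\otimes n}\in G_0$. Hence $G_1\cap \ker d_V=d_VG_0$, and the subgroup above is the cokernel of $d_Ud_V\colon G_0\to G_0$.

Identify a word in $P$ and $T$ with the set $I\subset\{1,\dots,n\}$ of positions of $P$. The letters $P$ and $T$ have the same parity, and we may take it to be even, so no Koszul signs appear. Thus $-d_Ud_V$ is the operator
\[\chi(I)=\sum_{i\in I}(I\setminus\{i\}).\]
On the span of the $k$-element sets we have $\chi\chi^t-\chi^t\chi=n-2k$. For $k=p-1$ this shows that $\chi\chi^t=\chi^t\chi+1$ is positive definite. So the map $\chi$ from $p$-element sets to $(p-1)$-element sets has finite cokernel. The sum of the coefficients of any element of its image is divisible by $p$, so this cokernel surjects onto $\Z/p$.
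\end{proof}

\subsection{From width to genus}

Large Dehn twists approximate level surgeries, and this lets us trade width for Heegaard genus. We state the result in the form needed in Section~\ref{sec:random}.

\begin{prop}\label{prop:gadget}
Let $g\geq 3$, let $p$ be a prime, let $\cS\subset\Mod$ be finite, and let $M>0$. There is $\phi\in\Mod$ such that $Y_{s_0\phi s_0}$ is a rational homology sphere and
\[r_p(s_0\phi s_0)>M\,r_0(s\phi s')\qquad\text{for all }s,s'\in\cS.\]
\end{prop}

\begin{proof}
For a cobordism $W$ from $\Sigma$ to $\Sigma$, write $Y_{sWs'}$ for the closed manifold $HsWs'H'$. Call $W$ \emph{suitable} if it has width at most $g$ and satisfies the conclusion of the proposition in place of $\phi$.

Let $W$ be the connected sum of $H'$, $m$ copies of $X_p$, and $H$. It has width at most $g$: we go from $\Sigma$ down to a sphere, then through the copies of $X_p$, and then back up to $\Sigma$. By Proposition~\ref{prop:basic}(2),
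\[r_p(Y_{s_0Ws_0})=r_p(X_p)^m\qquad\text{and}\qquad r_0(Y_{sWs'})=r_0(s)\,r_0(X_p)^m\,r_0(s').\]
Since $r_p(X_p)>r_0(X_p)$, the cobordism $W$ is suitable for large $m$.

Now take a suitable $W$ with as few handles as possible. If there are no handles, then $W$ is a mapping cylinder and we are done. Otherwise the first handle is a $2$-handle and the last is a $1$-handle, so some $2$-handle is immediately followed by a $1$-handle. The level between them is connected, so together they form the result of level surgery on a curve $c$ in a product $F\times[0,1]$. Let $W_N$ be obtained by replacing this piece with the mapping cylinder of $\tau_c^N$. It has width at most $g$ and two fewer handles.

The manifold $W_N$ is an integer surgery on the knot in $W$ dual to $c$, with framing growing linearly in $N$. So $Y_{s_0W_Ns_0}$ is a rational homology sphere for large $N$. Lemma~\ref{lem:wind}(1) and Proposition~\ref{prop:basic}(1) give, respectively,
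\[r_p(Y_{s_0W_Ns_0})\geq N\,r_p(Y_{s_0Ws_0})-O(1),\qquad r_0(Y_{sW_Ns'})\leq N\,r_0(Y_{sWs'})+O(1).\]
Thus $W_N$ is suitable for large $N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $g=3$ and $\cS=\{s_0\}$ in Proposition~\ref{prop:gadget}.
\end{proof}

\section{Generic Dehn twists}\label{sec:twists}

An affine function which is small at two integers is small at all nearby integers. The dimension of Floer homology behaves in the same way along a family of Dehn twists.

\begin{lem}\label{lem:convex}
Let $E$ be a manifold with torus boundary, let $\mu,\lambda$ be a basis of $H_1(\bdy E)$, and set $f(n)=r(E(\mu+n\lambda))$. If $n<n'$ and $n\equiv n'\pmod 4$, then for every integer $m$ we have
\[f(m)\leq(1+3|m-n|)\max\big(f(n),f(n')\big).\]
\end{lem}

\begin{proof}
Write $\alpha_n=\mu+n\lambda$ and $f(\infty)=r(E(\lambda))$. Suppose that two slopes $\alpha$ and $\beta$ have distance $q$. Level surgery on the curve $\beta\subset\bdy E\subset E(\alpha)$ gives the connected sum of $E(\beta)$ with a lens space of order $q$. The Dehn twist about $\beta$ and its inverse take $\alpha$ to $\alpha\pm q\beta$. By Proposition~\ref{prop:basic},
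\[q\,r(E(\beta))\leq r(E(\alpha))+r(E(\alpha-q\beta)).\]
Since $\alpha_n-2\alpha_{n+2}=-\alpha_{n+4}$, this gives
\begin{equation}\label{eqn:two}
2f(n+2)\leq f(n)+f(n+4).
\end{equation}
Since $\alpha_n-3\alpha_{n+3}=-(\alpha_{n+4}+\alpha_{n+5})$, and the slopes $\alpha_{n+4}$, $\alpha_{n+5}$ and their sum give a triad, it also gives $3f(n+3)\leq f(n)+f(n+4)+f(n+5)$. Two more triads show that
\[f(n+5)\leq f(n+4)+f(\infty)\qquad\text{and}\qquad f(\infty)\leq f(n+3)+f(n+4).\]
Hence
\begin{equation}\label{eqn:three}
2f(n+3)\leq f(n)+3f(n+4).
\end{equation}

Let $t=\max(f(n),f(n'))$. Inequality \eqref{eqn:two} holds for all $n$, so the sequence $f(n),f(n+2),\dots,f(n')$ is convex, and $f(n+4)\leq t$. Then $f(n+3)\leq 2t$ by \eqref{eqn:three}, and so $f(\infty)\leq 3t$. Finally, $f(m)\leq f(n)+|m-n|f(\infty)$.
\end{proof}

The next step is the argument of the Schwartz--Zippel lemma.

\begin{prop}\label{prop:generic}
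Let $\cE\subset\Mod$ be finite, let $d\geq 1$, and let $\eta>0$. There are a constant $c>0$ and a finitely supported probability measure $\kappa$ on the subgroup generated by the $d$th powers of Dehn twists with the following property. For every field and all $u,v\in\Mod$, if $b$ is $\kappa$-random, then with probability at least $1-\eta$ the manifold $Y_{ubv}$ is a rational homology sphere and
\[r(ubv)\geq c\max_{e\in\cE}r(uev).\]
\end{prop}

\begin{proof}
Any two rational Lagrangians can be made transverse by a mapping class, and transversality is a Zariski open condition. By quasi-compactness, we may enlarge $\cE$ so that for all $u,v$, some $Y_{uev}$ with $e\in\cE$ is a rational homology sphere. Choose Dehn twists $\tau_1,\dots,\tau_k$, with repetitions, so that each element of $\cE$ has the form
\[\tau^{\mathbf m}=\tau_1^{m_1}\cdots\tau_k^{m_k}\qquad\text{with }m_i\in\{-1,0,1\}.\]
Take an integer $q\geq 2k/\eta$. Let $\kappa$ be the distribution of $\tau^{\mathbf n}$, where the $n_i$ are independent and uniform in $\{4d,8d,\dots,4dq\}$.

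Fix $u$ and $v$, and choose $\mathbf m$ so that $\tau^{\mathbf m}\in\cE$ attains the maximum. Replace $m_1,\dots,m_k$ by $n_1,\dots,n_k$ one at a time. At each step, Lemma~\ref{lem:convex} shows that at most one of the $q$ values of $n_i$ divides $r$ by more than $12dq+4$. So the inequality holds with $c=(12dq+4)^{-k}$, except with probability $k/q$.

Now choose $\mathbf m$ so that $Y_{u\tau^{\mathbf m}v}$ is a rational homology sphere, and make the same replacements. A Dehn twist acts on homology by a transvection, so the determinant of the intersection matrix of the Heegaard diagram is an affine function of each exponent. At each step at most one value of $n_i$ makes it vanish. This accounts for a further probability of at most $k/q$.
\end{proof}

\section{Pairing}\label{sec:pairing}

The goal of this section is the following inequality.

\begin{thm}\label{thm:pair}
For each $g\geq 1$ there are a finite set $\cS\subset\Mod$ and a constant $C\geq 1$ such that, for every field and all $u,v\in\Mod$,
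\[r(uv)\leq C\,\max_{s\in\cS}r(us)\,\max_{s\in\cS}r(sv).\]
\end{thm}

We will bound $r(uv)$ by the sutured Floer homology of the two handlebodies, bound the latter by closing up with certain caps, and then replace these caps by handlebodies. We take the three steps in reverse order.

\subsection{Caps and handlebodies}

Baldwin and Bloom showed that the manifolds with a given connected boundary are generated by finitely many of them through triads; see \cite{Cul14, Ni25}. We need to know that handlebodies are enough. The argument with curves below is the one used by Santharoubane for skein algebras \cite{San18}.

\begin{lem}\label{lem:caps}
For every right cap $Z$ there are a finite set $\cS_Z\subset \Mod$ and a constant $C_Z$ such that $r(HuZ)\leq C_Z\max_{s\in\cS_Z}r(us)$ for every field and every $u\in\Mod$.
\end{lem}

\begin{proof}
Let $\cT$ be the smallest class of 3-manifolds with non-empty connected boundary which contains the handlebodies of all genera, and which contains the third member of a triad whenever it contains the other two. By Proposition~\ref{prop:basic}(1), the conclusion holds for every cap whose underlying manifold is in $\cT$. We show that $\cT$ contains every manifold with non-empty connected boundary. Write $Z[c]$ for the result of attaching a $2$-handle to $Z$ along a non-separating curve $c$.

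Let $B$ be a handlebody, and let $c_1,\dots,c_m\subset\bdy B$ be the Lickorish curves \cite{Lic64}. They are non-separating, any two of them meet at most once, and their twists generate the mapping class group. Each of them either meets a compressing disk once or bounds a disk. In the first case $B[c_i]$ is a handlebody. In the second it is the connected sum of a handlebody with $S^1\times S^2$, which forms a triad with two copies of that handlebody. So $B[c_i]\in\cT$.

Let $\cC$ be the smallest set of curves which contains all $c_i$, and which contains $\tau_c^{\pm1}(c')$ whenever it contains two curves $c,c'$ meeting once. For such curves, the manifolds $B[c]$, $B[c']$, and $B[\tau_c^{\pm1}(c')]$ form a triad. Indeed, they are fillings of the torus created by attaching a $2$-handle along the boundary of a neighborhood of $c\cup c'$. Therefore $B[c]\in\cT$ for all $c\in\cC$. Now $\tau_{c_i}^{\pm1}(c_j)\in\cC$ for all $i$ and $j$, and the rule generating $\cC$ is equivariant, so $\tau_{c_i}^{\pm1}(\cC)\subset\cC$. Thus $\cC$ is invariant under the mapping class group, and contains every non-separating curve.

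The class of manifolds $Z$ such that $Z[c]\in\cT$ for all non-separating $c$ therefore contains the handlebodies. It is closed under triads, so it contains $\cT$. In other words, $\cT$ is closed under attaching $2$-handles along non-separating curves. Every manifold with non-empty connected boundary is obtained from a handlebody by such attachments.
\end{proof}

\subsection{Sutured handlebodies}

We close up sutured manifolds in the manner of \cite{KM10}.

\begin{lem}\label{lem:sutured}
Let $\gamma$ be a balanced set of sutures on $\Sigma$. There are a finite set $\cS_\gamma\subset\Mod$ and a constant $C_\gamma$ such that, for every field and every $u\in \Mod$,
\[\dim\sfh(Hu,\gamma;\F)\leq C_\gamma\max_{s\in\cS_\gamma}r(us).\]
The corresponding statement holds for the right caps $vH'$.
\end{lem}

\begin{proof}
Attach product $1$-handles along $\gamma$, independently of $u$, until the suture is connected. This turns $(Hu,\gamma)$ into a sutured handlebody $(B,\gamma')$ with the same Floer homology, in which $R_+$ and $R_-$ are copies of a surface $R$ of some genus $h\geq 1$ with one boundary component. Glue $R\times[0,1]$ to $B$ by identifying its two ends with $R_\pm$ and its side with a neighborhood of $\gamma'$. We can vary the identification of one end by any mapping class $f$ of $R$. The resulting closed manifold is $HuZ_f$, for a right cap $Z_f$ that does not depend on $u$. The knot $\gamma'\subset Z_f$ has the Seifert surface $R\times\{1/2\}$, with complementary sutured manifold $(B,\gamma')$. Let $Z_f'$ be obtained from $Z_f$ by $2h$-surgery on this knot. If $HuZ_f$ is a rational homology sphere, Lemma~\ref{lem:top} gives
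\[\dim\sfh(Hu,\gamma;\F)\leq r(HuZ_f)+r(HuZ_f').\]

For each $u$, this is the case for some $f$. Indeed, the Lagrangian of $R\times[0,1]$ in $H_1(R_+;\Q)\oplus H_1(R_-;\Q)$ is the graph of an isomorphism determined by $f$. The Lagrangians which are graphs form a dense open subset of the Lagrangian Grassmannian, and $\mathrm{Sp}(2h,\Z)$ is Zariski dense in the symplectic group. So some $f$ makes this Lagrangian transverse to that of $B$.

For fixed $f$, the condition that $HuZ_f$ be a rational homology sphere is a Zariski open condition on the Lagrangian of $Hu$. Hence finitely many $f$ suffice for all $u$. Now apply Lemma~\ref{lem:caps} to the finitely many caps $Z_f$ and $Z'_f$. For right caps, exchange the two sides in this proof and in Lemma~\ref{lem:caps}.
\end{proof}

\subsection{Cutting along the Heegaard surface}

Over $\F_2$, the next lemma follows from the bordered pairing theorem \cite{LOT18} and Zarev's description of the idempotent summands of a bordered module as sutured Floer groups \cite{Zar10}. Since we only want an inequality, we can discard all the terms that involve the bordered algebra, and no signs for that algebra are needed.

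\begin{lem}\label{lem:neck}
There are balanced sets of sutures $\gamma_I,\gamma_I'$ on $\Sigma$, indexed by the $g$-element subsets $I\subset\{1,\dots,2g\}$, such that over any field
\[r(uv)\leq\sum_I\dim\sfh(Hu,\gamma_I;\F)\cdot\dim\sfh(vH',\gamma_I';\F)\]
whenever $Y_{uv}$ is a rational homology sphere.
\end{lem}

\begin{proof}
Fix a pointed matched circle representing $\Sigma$, and choose bordered Heegaard diagrams $\HD_1$ for $Hu$ and $\HD_2$ for $vH'$ \cite[Chapter 4]{LOT18}. Each has $2g$ $\alpha$-arcs. Their union is a diagram for $Y_{uv}$, in which the common boundary circle is cut by the $\alpha$-curves into $4g$ segments. One segment contains the basepoint. Mark a point in each of the others. There are no periodic domains, so the total multiplicity at the marked points defines a filtration on $\cfhat(Y_{uv})$. Thus $r(uv)$ is at most the dimension of the homology of the associated graded complex.

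A domain counted in this complex has multiplicity zero along the whole circle, so it is the sum of a domain in the interior of $\HD_1$ and a domain in the interior of $\HD_2$. In particular, it preserves the set $I$ of $\alpha$-arcs occupied in $\HD_1$, which has $g$ elements. The arcs occupied in $\HD_2$ are the complementary ones.

Form a balanced sutured diagram $\HD_1(I)$ as follows. Erase the $\alpha$-arcs not in $I$. For each arc in $I$, attach a band to the boundary at its two ends, and close the arc up along the core of the band. On the level of 3-manifolds, each band adds a $1$-handle to $Hu$, which is cancelled by the $2$-handle of the new $\alpha$-circle. So $\HD_1(I)$ represents $(Hu,\gamma_I)$, where $\gamma_I$ depends only on $I$ and the pointed matched circle. Define $\HD_2(I^c)$, representing $(vH',\gamma'_I)$, in the same way.

The $I$-summand of the associated graded complex has the same generators and the same domains as the sutured complex of $\HD_1(I)\sqcup\HD_2(I^c)$. These domains are supported in the part of the surface common to the two diagrams, so in the cylindrical formulation \cite{Lip06} they have the same moduli spaces. The orientations for $Y_{uv}$ restrict to a coherent orientation system for the sutured diagram, which is unique up to equivalence. So the homology of this summand is $\sfh(Hu,\gamma_I;\F)\otimes\sfh(vH',\gamma'_I;\F)$.
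\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Lemmas~\ref{lem:sutured} and \ref{lem:neck} give a set $\cS_0$ and a constant $C_0$ which work whenever $Y_{uv}$ is a rational homology sphere. In general, apply Proposition~\ref{prop:generic} with $\cE=\{1\}$, $d=1$, and $\eta=1/2$. For any $u,v$ there is $b\in\supp\kappa$ such that $Y_{ubv}$ is a rational homology sphere and
\[r(uv)\leq c^{-1}r(ubv)\leq c^{-1}C_0\max_{s\in\cS_0}r(us)\max_{s\in\cS_0}r(sbv).\]
So we may take $\cS=\cS_0\cup\cS_0\cdot\supp\kappa$.
\end{proof}

\section{Random Heegaard splittings}\label{sec:random}

The arguments in this section are modeled on the theory of products of random matrices \cite{FK60, GR86}. Fix $\cS$ and $C$ as in Theorem~\ref{thm:pair}, and enlarge $\cS$ to contain $1$ and $s_0$. Over a given field, define
\[\rho(u)=\max_{s\in\cS}r(us),\qquad \rho'(v)=\max_{s\in\cS}r(sv),\qquad \|w\|=\max_{s,s'\in\cS}r(sws').\]
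Theorem~\ref{thm:pair} says that $r(uv)\leq C\rho(u)\rho'(v)$. It follows that
\begin{equation}\label{eqn:sub}
\rho(uw)\leq C\rho(u)\|w\|,\qquad \rho'(wv)\leq C\|w\|\rho'(v),\qquad \|uv\|\leq C\|u\|\,\|v\|.
\end{equation}
For each $u$ there is $v$ with $Y_{uv}=S^3$, so the integer $\rho(u)$ is at least $1$. The same holds for $\rho'(v)$ and $\|w\|$.

For $m\leq n$, let $w_{m,n}$ be the product of the steps $m+1,\dots,n$ of the random walk, so that $w_n=w_mw_{m,n}$.

\subsection{Growth rates}

A random word of bounded length usually reverses the inequality of Theorem~\ref{thm:pair}, whatever is on either side of it.

\begin{prop}\label{prop:reverse}
Fix a field and $\eta>0$. There are $L\geq 1$ and $\e>0$ such that, for all $u,v\in\Mod$, each of the following holds with probability at least $1-\eta$.
\begin{enumerate}
\item The manifold $Y_{uw_Lv}$ is a rational homology sphere, and $r(uw_Lv)\geq\e\,\rho(u)\rho'(v)$.
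\item We have $\|uw_Lv\|\geq\e\,\|u\|\,\|v\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c_1,\dots,c_g\subset\Sigma$ be a complete system of meridians for $H$. For $s,s'\in\cS$, level surgery on these curves in the surface between $Hus$ and $s'vH'$ produces $Y_{us}\#Y_{s'v}$. Let $\cE$ be the set of all elements $s\,\tau_{c_1}^{i_1}\cdots\tau_{c_g}^{i_g}s'$ with $s,s'\in\cS$ and $i_j\in\{0,1\}$. Using Proposition~\ref{prop:basic}, with one triad for each curve, we get
\[\rho(u)\rho'(v)\leq 2^g\max_{e\in\cE}r(uev).\]

Let $\Gamma$ be the finite index subgroup generated by $\supp\nu$, and choose $t\geq 1$ with $1\in\supp\nu^{*t}$. The sets $\supp\nu^{*kt}$ increase with $k$, and their union $\Gamma'$ is a subgroup. Indeed, it is closed under products, and $x^{-1}=(x^{-1})^t x^{t-1}$ lies in $\Gamma'$ whenever $x$ does. If $a\in\supp\nu$, then $\Gamma$ is covered by the cosets $\Gamma'a^{-j}$ with $0\leq j<t$. So $\Gamma'$ has finite index in $\Mod$, and contains the $d$th powers of all Dehn twists for some $d$.

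Let $\kappa$ and $c$ be given by Proposition~\ref{prop:generic} for $\cE$, $d$, and $\eta/2$. Then $\supp\kappa\subset\supp\nu^{*L_0}$ for some $L_0$, so $\nu^{*L_0}=\theta\kappa+(1-\theta)\kappa'$ for some $0<\theta<1$ and a probability measure $\kappa'$. Take $L=kL_0$ with $(1-\theta)^k\leq\eta/2$. We can generate $w_L$ as a product of $k$ independent blocks, each of which is drawn from $\kappa$ with probability $\theta$ and from $\kappa'$ otherwise. Except with probability $\eta/2$, some block is drawn from $\kappa$.

Condition on the position of the first such block and on all the other blocks. Then $w_L=aba'$, where $b$ is $\kappa$-random and $a,a'$ lie in a fixed finite set. Except with probability $\eta/2$, the manifold $Y_{uw_Lv}$ is a rational homology sphere and
\[r(uw_Lv)\geq 2^{-g}c\,\rho(ua)\rho'(a'v)\geq \frac{2^{-g}c}{C^2\|a^{-1}\|\,\|a'^{-1}\|}\,\rho(u)\rho'(v),\]
where the last step uses \eqref{eqn:sub}. This proves (1). For (2), choose $s,s'\in\cS$ with $\rho(su)=\|u\|$ and $\rho'(vs')=\|v\|$, and apply (1) to $su$ and $vs'$.
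\end{proof}

By \eqref{eqn:sub}, the process $\log (C\|w_{m,n}\|)$ is non-negative and subadditive. By Kingman's theorem \cite{Kin68}, $\frac1n\log\|w_n\|$ converges almost surely and in mean to the constant
\begin{equation}\label{eqn:rate}
\Lambda=\inf_{n\geq1}\frac1n\,\Ex\log\big(C\|w_n\|\big).
\end{equation}

\begin{prop}\label{prop:rate}
The manifold $Y_n$ is a rational homology sphere with probability tending to one, and $\frac1n\log r(w_n)\to\Lambda$ in probability.
\end{prop}

\begin{proof}
We have $r(w_n)\leq\|w_n\|$. For the lower bound, fix $\eta$, and take $L$ and $\e$ from Proposition~\ref{prop:reverse}. Write $w_n=bw'b'$, where $b$ and $b'$ have length $L$, and choose $s\in\cS$ with $\rho(sw')=\|w'\|$. Apply Proposition~\ref{prop:reverse}(1) once to $b$ and once to $b'$. With probability at least $1-2\eta$, the manifold $Y_n$ is a rational homology sphere and
\[r(bw'b')\geq\e\,\rho'(w'b')\geq\e\,r(sw'b')\geq\e^2\|w'\|.\]
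Since $w'$ is distributed as $w_{n-2L}$, and $\eta$ is arbitrary, the result follows.
\end{proof}

\subsection{Comparing growth rates}

To use many places in the same word at once, we need a version of Proposition~\ref{prop:reverse} that holds for all future times. Fix a field, take $L$ and $\e$ for $\eta=1/8$, and let $B$ be the maximum of $\|\cdot\|$ on $\supp\nu^{*L}$. Set $\delta=\e^2/(C^2B)$.

\begin{lem}\label{lem:maximal}
Let $u,v\in\Mod$, and let $b$ be $\nu^{*L}$-random and independent of the walk $(w_n)$. With probability at least $3/4$, we have
\[\|ubvw_n\|\geq\delta\,\|u\|\,\|vw_n\|\qquad\text{for all }n\geq 0.\]
\end{lem}

\begin{proof}
Let $T$ be the first time at which the inequality fails, and fix $N$. Suppose $T\leq N-L$, and condition on $b$ and on the walk up to time $T$. Applying Proposition~\ref{prop:reverse}(2) to the next $L$ steps, we see that with conditional probability at least $7/8$,
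\[\|vw_N\|\geq\e\,\|vw_T\|\,\|w_{T+L,N}\|.\]
In that case \eqref{eqn:sub} gives
\[\|ubvw_N\|\leq C^2B\,\|ubvw_T\|\,\|w_{T+L,N}\|<C^2B\,\delta\,\e^{-1}\|u\|\,\|vw_N\|=\e\,\|u\|\,\|vw_N\|.\]
By Proposition~\ref{prop:reverse}(2) applied to $b$, this last event has probability at most $1/8$. Hence the probability that $T\leq N-L$ is at most $1/7$, for every $N$.
\end{proof}

\begin{prop}\label{prop:gap}
Let $|\cdot|\colon\Mod\to[1,\infty)$ satisfy $|w|\leq\|w\|$ and $|uv|\leq C|u|\,|v|$. If the ratio $\|w\|/|w|$ is unbounded on $\Mod$, then
\[\lim_{n\to\infty}\frac1n\,\Ex\log\|w_n\|>\lim_{n\to\infty}\frac1n\,\Ex\log|w_n|.\]
\end{prop}

\begin{proof}
Both limits exist by subadditivity. Let $D(w)=\log(\|w\|/|w|)\geq 0$. Multiplying $w$ by a fixed element changes $D$ by a bounded amount, so $D$ is also unbounded on the finite index subgroup $\Gamma$ generated by $\supp\nu$. Choose $\phi\in\Gamma$ with
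\[D(\phi)\geq 1+\log\big(C^4B^2\delta^{-2}\big),\]
and choose $\ell$ with $\pi=\nu^{*\ell}(\phi)>0$.

Divide the walk into rounds of length $M=2L+\ell$. Write the product of the steps in round $j$ as $b_j\phi_jb_j'$, where $b_j$ and $b'_j$ have length $L$. Call round $j$ \emph{good} if $\phi_j=\phi$ and
\begin{equation}\label{eqn:good}
\|w_n\|\geq\delta^2\,\|w_{(j-1)M}\|\,\|\phi\|\,\|w_{jM,n}\|\qquad\text{for all }n\geq jM.
\end{equation}
Condition on the earlier rounds and on $\phi_j=\phi$. Apply Lemma~\ref{lem:maximal} with $(u,b,v)=(w_{(j-1)M},b_j,\phi)$ to the walk that follows $\phi_j$, and with $(u,b,v)=(\phi,b'_j,1)$ to the walk that follows $b'_j$. With probability at least $1/2$ both conclusions hold, and together they give \eqref{eqn:good}. So each round is good with probability at least $\pi/2$.

If round $j$ is good and $n\geq jM$, then we also have $|w_n|\leq C^4B^2\,|w_{(j-1)M}|\,|\phi|\,|w_{jM,n}|$. Dividing \eqref{eqn:good} by this inequality gives
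\[D(w_n)\geq D(w_{(j-1)M})+D(\phi)+D(w_{jM,n})-\log\big(C^4B^2\delta^{-2}\big)\geq D(w_{(j-1)M})+1.\]
By induction, $D(w_{kM})$ is at least the number of good rounds among the first $k$. Therefore $\Ex D(w_{kM})\geq k\pi/2$, and the two limits differ by at least $\pi/(2M)$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\|\cdot\|_0$ and $\|\cdot\|_p$ for the function $\|\cdot\|$ over $\Q$ and $\F_p$, and let $\Lambda_0$ and $\Lambda_p$ be the corresponding constants \eqref{eqn:rate}. The two convergence statements are Proposition~\ref{prop:rate}.

By \eqref{eqn:uct} we have $\|w\|_0\leq\|w\|_p$. Since $s_0\in\cS$, Proposition~\ref{prop:gadget} shows that $\|w\|_p/\|w\|_0$ is unbounded. Proposition~\ref{prop:gap}, over $\F_p$ and with $|\cdot|=\|\cdot\|_0$, gives $\Lambda_p>\Lambda_0$. Lens spaces show that $\|\cdot\|_0$ is unbounded, so the same proposition over $\Q$, with $|\cdot|=1$, gives $\Lambda_0>0$.

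Finally, fix $n$. Only finitely many manifolds enter into $\Ex\log\|w_n\|_p$, and for large $p$ none of them has $p$-torsion in its Floer homology. The set $\cS$ and the constant $C$ do not depend on the field, so \eqref{eqn:rate} gives
\[\limsup_{p\to\infty}\Lambda_p\leq\frac1n\,\Ex\log\big(C\|w_n\|_0\big).\]
Letting $n\to\infty$, we obtain $\Lambda_p\to\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $0<c<\Lambda_p-\Lambda_0$. By Theorem~\ref{thm:main} and \eqref{eqn:uct}, with probability tending to one we have $t_p\geq e^{cn}r_0(Y_n)$ and $r_0(Y_n)\geq 1$. The torsion subgroup has order at least $p^{t_p}$.
\end{proof}

\section{A discussion of homology spheres and knots}\label{sec:discussion}

We end by explaining why our argument does not prove Conjecture~\ref{conj}. Proposition~\ref{prop:generic} uses powers of Dehn twists about non-separating curves, and its proof uses Floer homology only through Proposition~\ref{prop:basic}. The function which assigns to $Y$ the order of $H_1(Y;\Z)$, or zero if this group is infinite, also satisfies Proposition~\ref{prop:basic}. That function vanishes on entire cosets of the Torelli group, so for it the conclusion of Proposition~\ref{prop:generic} is false when $\kappa$ is supported in the Torelli group. A proof for integer homology spheres must therefore use more about Floer homology than triads and connected sums.

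For knots, one would need a version of Lemma~\ref{lem:caps} in which the handlebodies are replaced by trivial tangles in a ball, together with a version of Theorem~\ref{thm:three} for knots in $S^3$ of bounded bridge number.

\begin{rmk}
The gap $\pi/(2M)$ in the proof of Proposition~\ref{prop:gap} is governed by the probability of one specific long word, and is very small. So Theorem~\ref{thm:main} is consistent with the absence of torsion in the manifolds that are small enough for direct computation.
\end{rmk}

\begin{thebibliography}{HKMP19}

\bibitem[AM25]{AM25} M.~Abouzaid and C.~Manolescu, \emph{Canonical orientations in Heegaard Floer theory}, arXiv:2510.20062.

\bibitem[BBG+18]{BBG18} H.~Baik, D.~Bauer, I.~Gekhtman, U.~Hamenst\"adt, S.~Hensel, T.~Kastenholz, B.~Petri, and D.~Valenzuela, \emph{Exponential torsion growth for random 3-manifolds}, Int. Math. Res. Not. IMRN (2018), 6497--6534.

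\bibitem[CLW26]{CLW26} Z.~Cheng, Z.~Li, and J.~Wang, \emph{Torsion in Heegaard Floer homology}, arXiv:2612.22472.

\bibitem[Cul14]{Cul14} L.~Culler, \emph{3-manifolds modulo surgery triangles}, arXiv:1410.3755.

\bibitem[DT06]{DT06} N.~Dunfield and W.~Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. \textbf{166} (2006), 457--521.

\bibitem[FK60]{FK60} H.~Furstenberg and H.~Kesten, \emph{Products of random matrices}, Ann. Math. Statist. \textbf{31} (1960), 457--469.

\bibitem[GR86]{GR86} Y.~Guivarc'h and A.~Raugi, \emph{Products of random matrices: convergence theorems}, Contemp. Math. \textbf{50} (1986), 31--54.

\bibitem[HKMP19]{HKMP19} M.~Hedden, M.~H.~Kim, T.~Mark, and K.~Park, \emph{Irreducible 3-manifolds that cannot be obtained by 0-surgery on a knot}, Trans. Amer. Math. Soc. \textbf{372} (2019), 7619--7638.

\bibitem[JM08]{JM08} S.~Jabuka and T.~Mark, \emph{On the Heegaard Floer homology of a surface times a circle}, Adv. Math. \textbf{218} (2008), 728--761.

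\bibitem[Juh06]{Juh06} A.~Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. \textbf{6} (2006), 1429--1457.

\bibitem[Juh08]{Juh08} A.~Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. \textbf{12} (2008), 299--350.

\bibitem[Kin68]{Kin68} J.~F.~C.~Kingman, \emph{The ergodic theory of subadditive stochastic processes}, J. Roy. Statist. Soc. Ser. B \textbf{30} (1968), 499--510.

\bibitem[KP21]{KP21} D.~Knowles and I.~Petkova, \emph{Bordered Floer homology with integral coefficients for manifolds with torus boundary}, arXiv:2104.15120.

\bibitem[KM10]{KM10} P.~Kronheimer and T.~Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. \textbf{84} (2010), 301--364.

\bibitem[Lic64]{Lic64} W.~B.~R.~Lickorish, \emph{A finite set of generators for the homeotopy group of a 2-manifold}, Proc. Cambridge Philos. Soc. \textbf{60} (1964), 769--778.

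\bibitem[Lip06]{Lip06} R.~Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. \textbf{10} (2006), 955--1096.

\bibitem[LOT18]{LOT18} R.~Lipshitz, P.~Ozsv\'ath, and D.~Thurston, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. \textbf{254} (2018), no.~1216.

\bibitem[Mah10]{Mah10} J.~Maher, \emph{Random Heegaard splittings}, J. Topol. \textbf{3} (2010), 997--1025.

\bibitem[Ni25]{Ni25} Y.~Ni, \emph{Generation of sutured manifolds}, arXiv:2502.02808.

\bibitem[OSS14]{OSS14} P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o, \emph{Combinatorial Heegaard Floer homology and sign assignments}, Topology Appl. \textbf{166} (2014), 32--65.

\bibitem[OS04a]{OS04a} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. \textbf{159} (2004), 1027--1158.

\bibitem[OS04b]{OS04b} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. \textbf{159} (2004), 1159--1245.

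\bibitem[OS04c]{OS04c} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004), 58--116.

\bibitem[OS05]{OS05} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology \textbf{44} (2005), 1281--1300.

\bibitem[OS11]{OS11} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. \textbf{11} (2011), 1--68.

\bibitem[San18]{San18} R.~Santharoubane, \emph{Algebraic generators of the skein algebra of a surface}, arXiv:1803.09804.

\bibitem[Tru21]{Tru21} L.~Truong, \emph{A refinement of the Ozsv\'ath--Szab\'o large integer surgery formula and knot concordance}, arXiv:1904.00288.

\bibitem[Zar10]{Zar10} R.~Zarev, \emph{Joining and gluing sutured Floer homology}, arXiv:1010.3496.

\bibitem[Zho22]{Zho22} H.~Zhou, \emph{A filtered mapping cone formula for cables of the knot meridian}, arXiv:2208.11289.

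\end{thebibliography}

\end{document}
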